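\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Beyond the Behrend bound for the\\ Brown--Erd\H{o}s--S\'os $(7,4)$-problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(7,4)$-conjecture, the first open case of the Brown--Erd\H{o}s--S\'os conjecture, says that an $n$-vertex triple system in which no seven vertices span four edges has $o(n^2)$ edges. Since the work of Ruzsa and Szemer\'edi in the 1970s, the densest known examples have had $n^2\exp(-\Theta(\sqrt{\log n}))$ edges. We construct examples with $n^2\exp(-O((\log\log n)^3))$ edges. We also show that the counting version of the conjecture is false: there are linear triple systems with $\Omega(n^2)$ edges and only $o(n^3)$ sets of four edges on seven vertices.
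\end{abstract}

\section{Introduction}

A \emph{$(v,e)$-configuration} in a $3$-uniform hypergraph ($3$-graph) is a set of $e$ edges spanning at most $v$ vertices. Let $f(n,v,e)$ be the largest number of edges in an $n$-vertex $3$-graph with no such configuration. A $3$-graph is \emph{linear} if any two edges share at most one vertex. The conjecture of Brown, Erd\H{o}s and S\'os \cite{BES} states that $f(n,e+3,e)=o(n^2)$ for every $e\ge3$. The case $e=3$ is the theorem of Ruzsa and Szemer\'edi \cite{RS}. All other cases are open.

\paragraph{Previous results.}
Approximate versions of the conjecture are known with $e+3$ replaced by $e+\lfloor\log_2e\rfloor+2$ (S\'ark\"ozy and Selkow \cite{SS}) or by $e+O(\log e/\log\log e)$ (Conlon, Gishboliner, Levanzov and Shapira \cite{CGLS}). Janzer, Methuku, Milojevi\'c and Sudakov \cite{JMMS} obtained a power saving at $e+\lfloor\log_2e\rfloor+38$. Shapira and Tyomkyn \cite{ShT} reduced the version with $e+O(1)$ to a Tur\'an problem for graphs. For $e=4$, Solymosi \cite{So} proved the conjecture for triple systems coming from groups. Gishboliner and Solymosi \cite{GS}, improving on Santos and Tyomkyn \cite{SaT}, showed that a linear $3$-graph with no $(7,4)$-configuration covers at most a $4/9+o(1)$ fraction of all pairs.

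In the other direction, the best known bound has been
\[
f(n,7,4)\ge n^2\exp\bigl(-O(\sqrt{\log n})\bigr).
\]
It comes from the Ruzsa--Szemer\'edi construction for the $(6,3)$-problem, which uses Behrend's progression-free sets \cite{Be}. Later constructions of progression-free and corner-free sets, such as \cite{EHPS,Gr,LS}, improve the implied constant. Recently Kong, Shangguan and Wang \cite{KSW} proved that $f(n,e+3,e)\ge n^2\exp(-O((\log n)^{2/3}))$ for all $3\le e\le11$.

\paragraph{New results.}
Our main theorem replaces $\sqrt{\log n}$ by a power of $\log\log n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all large $n$,
\[
f(n,7,4)\ge n^2\exp\bigl(-C(\log\log n)^3\bigr).
\]
The examples are linear and tripartite.
\end{theorem}

In particular, no bound $f(n,7,4)\le n^2\exp(-(\log n)^c)$ with $c>0$ can hold. Savings of this shape do hold for three-term progressions \cite{KM} and for corners \cite{JLLOS}, the additive problems behind the earlier constructions. Since every $(8,5)$-configuration contains a $(7,4)$-configuration, Theorem~\ref{thm:main} also applies to $f(n,8,5)$.

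Our second result concerns constant density. By the triangle removal lemma, a linear $3$-graph with $\Omega(n^2)$ edges contains $\Omega(n^3)$ $(6,3)$-configurations. For $(7,4)$-configurations, the count in a random-like system is again of order $n^3$. We show that the corresponding counting statement fails.

\begin{theorem}\label{thm:count}
For all large $n$ there is a linear $3$-graph with $n$ vertices, at least $n^2/40000$ edges, and at most $n^{3-1/(60\log\log n)}$ $(7,4)$-configurations.
\end{theorem}

Thus the $(7,4)$-conjecture cannot be proved by an argument that produces $\Omega(n^3)$ configurations, as the removal lemma does for $e=3$. Neither theorem disproves the conjecture, and the version with $e+O(1)$ vertices also remains open.

Burr, Erd\H{o}s, Graham and S\'os \cite{BEGS} asked whether a graph with $\Omega(n^2)$ edges can be edge-coloured with $n$ colours so that every $4$-cycle is rainbow; see also \cite{GyS}. Take the $3$-graph of Theorem~\ref{thm:main}, with parts $X,Y,Z$, and give the pair $yz$ colour $x$ whenever $xyz$ is an edge. A $4$-cycle with a repeated colour would give a $(7,4)$-configuration, so we obtain the following.

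\begin{corollary}
There are $n$-vertex graphs with $n^2\exp(-O((\log\log n)^3))$ edges that have a proper edge-colouring with at most $n$ colours in which every $4$-cycle is rainbow.
\end{corollary}

\paragraph{The method.}
We construct $3$-graphs in which a pair may lie in up to $M$ edges, but which avoid the pattern underlying a $(7,4)$-configuration. We call this pattern a crossing. The multiplicity $M$ can be both gained and spent.

\begin{enumerate}
\item \emph{Gaining it.} Consider the relation $xyz\approx I$ in a compact group of dimension $d$. A Behrend-type constraint makes crossings among nearby points exponentially rare in $d$. This allows multiplicity $2^{\Omega(d)}$, provided that crossings among distant points are excluded in some other way.
\item \emph{Spending it.} Given a $3$-graph of multiplicity $M$, we can divide a new vertex space into $M$ cells and consider only crossings with two corresponding vertices in the same cell.
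\item \emph{Gaining more than we spend.} For the group $\SO(L)^k$, distant crossings can be excluded using auxiliary tori whose dimension is only about $2d/L$. Only these tori need to be divided into cells. This rests on a cancellation identity, whose simplest form proves Theorem~\ref{thm:count}.
\end{enumerate}

Together these steps square $M$ while losing a factor $\exp(O((\log\log M)^2))$ in density. Repeating this $O(\log\log n)$ times proves Theorem~\ref{thm:main}.

Passing to a level set of a quadratic function is Behrend's idea. Thickened geometric constructions followed by random sampling appear in \cite{GW,GJ}. The use of a Hamming distance modulo an integer in Section~\ref{sec:count} resembles the matching vector families of \cite{DGY}. Inserting a function of one coordinate into the equation for another is used, for a different purpose, in \cite{KSW}.

All implied constants are absolute. Logarithms are natural unless a base is shown.

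\section{Crossings and tests}

We view a tripartite $3$-graph, finite or not, as a subset of $X\times Y\times Z$. Two edges $(x,y,z)$ and $(x,y',z')$ are \emph{$X$-linked} if each of the pairs $(y,z')$ and $(y',z)$ lies in an edge. They form an \emph{$X$-crossing} if, in addition, $y\ne y'$ and $z\ne z'$. The corresponding notions for $Y$ and $Z$ are defined by permuting the parts cyclically. A \emph{crossing} is a crossing of any of the three types.

\begin{lemma}\label{lem:crossing}
In a linear tripartite $3$-graph, every $(7,4)$-configuration consists of a crossing and the two edges witnessing it. Hence there are at most as many $(7,4)$-configurations as crossings.
\end{lemma}

\begin{proof}
Suppose three edges of the configuration share a vertex, say $x\in X$. They span seven vertices, only one of which is in $X$. The fourth edge must therefore contain $x$, and by linearity it has two new vertices, a contradiction.

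So all degrees are at most two. There are twelve incidences, so at least five vertices have degree two. By linearity, at least five of the six pairs of edges intersect. Hence there are two edges each meeting all the others, say $(x,y,z)$ and $(x,y',z')$. Each remaining edge avoids $x$, so it contains $(y,z')$ or $(y',z)$. By linearity, one contains the first pair and the other contains the second.
\end{proof}

Given $y,y',z,z'$ and a function $T$ on $Y\times Z$, put
\[
\square T=T(y,z)+T(y',z')-T(y,z')-T(y',z).
\]
We write $\Delta$ for a primed quantity minus the corresponding unprimed one. If $T(y,z)=\ip{u(y)}{v(z)}$, then $\square T=\ip{\Delta u}{\Delta v}$.

A \emph{test} is a real function $T$ on pairs, together with a \emph{width} $w>0$ and an integer \emph{modulus} $K$. It gives each pair the colour $\lfloor T/w\rfloor\bmod K$.

\begin{lemma}\label{lem:test}
If the four pairs in $\square T$ have the same colour and $|\square T|\le(K-2)w$, then $|\square T|<2w$.
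\end{lemma}

\begin{proof}
We have $\square T/w=jK+r$ with $j\in\Z$ and $|r|<2$. The assumed bound forces $j=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

Let $X=Y=Z=\{\pm1\}^d\times\Z_{8d}^d$, and write $x=(x_0,x_1)$, and so on. With products taken coordinatewise, define the edges by
\[
z_0=x_0y_0,\qquad z_1=x_1+x_0y_1+y_0.
\]
Any two of $x,y,z$ determine the third, so this is a Latin square of order $(16d)^d$. Let $T(y,z)\in\{0,\dots,8d-1\}$ be the residue of $\ip{y_0}{z_1}-\ip{z_0}{y_1}$. For any two edges $(x,y,z)$ and $(x,y',z')$,
\begin{equation}\label{eq:cancel}
\square T\equiv\ip{\Delta y_0}{x_0\Delta y_1+\Delta y_0}-\ip{x_0\Delta y_0}{\Delta y_1}\equiv4h\pmod{8d},
\end{equation}
where $h\le d$ is the Hamming distance between $y_0$ and $y_0'$.

Colour each edge by $\lfloor 2T(y,z)/d\rfloor$, using $16$ colours. If two edges are $X$-linked within a colour class, then $|\square T|<d$, so \eqref{eq:cancel} gives $h<d/4$. By Hoeffding's inequality, at most an $e^{-d/8}$ fraction of the pairs $(y,y')$ have this property.

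Now take the direct product of this Latin square, the two squares obtained from it by permuting the parts cyclically, and the addition table of $\Z_t$. This is a Latin square of order $q=t(16d)^{3d}$, coloured with $16^3$ colours. Its largest colour class is linear and has at least $q^2/4096$ edges. An $X$-crossing is determined by $(x,y,y')$, so the first factor shows that this class has at most $q^3e^{-d/8}$ of them. The next two factors give the same bound for the other two types.

Choose $d=\lfloor\log n/(7\log\log n)\rfloor$, so that $(16d)^{3d}\le n^{3/7}$ for large $n$. Take $t$ maximal with $3q\le n$, and add isolated vertices. Then $q=(1-o(1))n/3$, and the theorem follows from Lemma~\ref{lem:crossing}. \qed

\section{The iteration}

\begin{definition}
An \emph{$(M,c)$-system of order $n$} is a tripartite $3$-graph with parts of size $n$ and at least $cMn^2$ edges, which has no crossing and in which every pair lies in at most $M$ edges.
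\end{definition}

\begin{definition}
An \emph{$(M,p,\beta,\gamma)$-model} consists of a probability space $\Omega$, a partition of $\Omega$ into $M$ \emph{cells} of equal measure, and a measurable set $W\subseteq\Omega^3$, viewed as a tripartite $3$-graph, with the following properties.
\begin{enumerate}
\item[(W1)] If any two coordinates are fixed, the set of points completing them to a triple in $W$ has measure at most $p$.
\item[(W2)] The measure of $W$ is at least $\gamma p$.
\item[(W3)] Fix $(x,y,z)\in W$. Consider the pairs $(y',z')$ such that $(x,y',z')$ is an edge $X$-linked to $(x,y,z)$, and such that $y,y'$ share a cell or $z,z'$ share a cell. These pairs are contained in a set of measure at most $\beta p^2$. The same holds with the parts permuted cyclically.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:compose}
Suppose there are an $(M,c)$-system of order $n$ and an $(M,p,\beta,\gamma)$-model with $0<Mp\le1$. Let $M'\ge50$ satisfy $\beta(M')^2\le1$, and put $N=\lfloor M'/(25Mp)\rfloor$. Then there is an $(M',c\gamma/100)$-system of order $nN$.
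\end{lemma}

\begin{proof}
Let $H$ be the given system and put $\lambda=NMp$. Then $1\le M'/50\le\lambda\le M'/25$.

Assign an independent uniformly random cell to each vertex of $H$. Replace the vertex by $N$ copies, and give each copy an independent uniformly random point of its cell. Define $H'$ on the copies by making a triple an edge if it lies over an edge of $H$ and its three points form a triple of $W$. For a fixed triple over an edge of $H$, the three points are independent and uniform in $\Omega$. Hence
\[
\mathbb E\,|H'|\ge cMn^2N^3\gamma p=c\gamma\lambda(nN)^2.
\]

Fix such a triple $e$, lying over $(x,y,z)\in H$, and condition on its three points, assuming that they form a triple of $W$. The point of any other copy of $x$, $y$ or $z$ then has density at most $M$ on $\Omega$. The point of a copy of any other vertex is uniform. Points in different parts remain independent.

By (W1), the expected number of other edges containing a given pair of $e$ is at most $NMp+(M-1)Np\le2\lambda$. So, with probability at least $3/4$, at most $24\lambda$ other edges share a pair with $e$.

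Suppose that $e$ forms an $X$-crossing with an edge $e'$ lying over $(x,y',z')$. Then $(x,y,z)$ and $(x,y',z')$ are $X$-linked in $H$. Since $H$ has no crossing, $y=y'$ or $z=z'$. The points of the two vertices of $e'\setminus e$ therefore lie in the set described in (W3). The case $(y',z')=(y,z)$ contributes at most $N^2M^2\beta p^2$ to the expected number of such $e'$. There are at most $2(M-1)$ other choices of $(y',z')$, and each contributes at most $N^2M\beta p^2$. Summing over all three types, the expected number of crossings containing $e$ is at most $9\beta\lambda^2<1/4$.

Delete every edge that belongs to a crossing or shares a pair with more than $24\lambda$ other edges. Conditional on being present, each edge survives with probability at least $1/2$. So some outcome leaves at least $c\gamma\lambda(nN)^2/2\ge(c\gamma/100)M'(nN)^2$ edges. No crossing remains, and every pair lies in at most $24\lambda+1\le M'$ edges.
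\end{proof}

The remaining sections prove the following.

\begin{proposition}\label{prop:model}
There is an absolute constant $C_0\ge1$ such that, for every sufficiently large power of two $m$ and every $0<p\le\exp(-C_0m\log^2m)$, there is a $(2^m,\,p,\,2^{-4m},\,p^{1/m})$-model.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a sufficiently large power of two $m_0$. A single edge is a $(2^{m_0},2^{-m_0})$-system of order $1$. Given a $(2^m,c_m)$-system of order $n_m$, apply Proposition~\ref{prop:model} and Lemma~\ref{lem:compose} with $p=\exp(-C_0m\log^2m)$ and $M'=2^{2m}$. This gives a $(2^{2m},c_{2m})$-system of order $n_{2m}$, where
\[
c_{2m}=\tfrac1{100}\,c_m\exp(-C_0\log^2m),\qquad
n_{2m}\le n_m2^m\exp(C_0m\log^2m).
\]
Consequently there is an absolute constant $C_1$ such that, for every power of two $m\ge m_0$,
\[
\log(1/c_m)\le C_1\log^3m,\qquad \log n_m\le C_1m\log^2m.
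\]

Given a large $n$, let $m$ be the largest power of two with $(C_0+C_1+1)m\log^2m\le\log n$. Put $N=\lfloor n/n_m\rfloor$ and $p=2/(2^mN)$. Then $p\le\exp(-C_0m\log^2m)$, and the maximality of $m$ gives $\log(1/p)=O(m\log^2m)$. Apply the proposition and the lemma once more, with this $p$ and $M'=50$. We obtain a $(50,c)$-system of order $n_mN\in[n/2,n]$ with
\[
\log(1/c)=O(\log^3m)=O((\log\log n)^3).
\]
Each edge shares a pair with fewer than $150$ others, so a greedy choice gives a linear subgraph with at least a $1/150$ fraction of the edges. By Lemma~\ref{lem:crossing}, it has no $(7,4)$-configuration. Finally, replace $n$ by $\lfloor n/3\rfloor$ and add isolated vertices.
\end{proof}

\section{Geometric preliminaries}

From now on, $m$ is a sufficiently large power of two. Set
\[
L=10^4\log_2m,\qquad k=\Bigl\lfloor\frac{m}{27L\log_2m}\Bigr\rfloor,\qquad D=kL,\qquad d=\frac{D(L-1)}2,\qquad\kappa=m^{-3}.
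\]
Then
\begin{equation}\label{eq:dims}
27D\log_2m\le m,\qquad DL\le400m,\qquad d\ge120m.
\end{equation}

Let $G=\SO(L)^k$, regarded as a group of block-diagonal $D\times D$ matrices with Haar probability measure. Its dimension is $d$. We write $|\cdot|$ and $\ip{\cdot}{\cdot}$ for the Euclidean norm and inner product on both vectors and matrices. This matrix norm is submultiplicative and is invariant under multiplication by elements of $G$.

For $1\le l\le L$, let $v_l\in\R^D$ have a $1$ in position $l$ of every block and zeros elsewhere. If $B$ is block-diagonal, the vectors $Bv_1,\dots,Bv_L$ list the $DL$ entries in its blocks. In particular, $|Bv_l|\le|B|$. For $g\in G$ we have $|gv_l|=\sqrt k\le\sqrt m$.

\subsection{Small balls}

Let $\nu(\delta)$ be the Haar measure of $\{g\in G:|g-I|\le\delta\}$.

\begin{lemma}\label{lem:ball}
Let $0<\delta\le10^{-3}$ and $0<r\le2\delta$. Every Euclidean ball of radius $r$ in $\R^{D\times D}$ meets $G$ in a set of Haar measure at most $(1.01r/\delta)^d\,\nu(\delta)$.
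\end{lemma}

\begin{proof}
Haar measure is proportional to $d$-dimensional Hausdorff measure on $G$. Let $\omega$ be the volume of the unit ball in $\R^d$. Let $\pi$ be the orthogonal projection onto the $d$-dimensional space of block-diagonal skew-symmetric matrices.

We may assume that the ball meets $G$ and, after multiplying by an element of $G$, that it contains $I$. Suppose $I+s$ and $I+s'$ lie in its intersection with $G$. Then $|s|,|s'|\le4\delta$. Orthogonality gives $s+s^{\top}=-s^{\top}s$, and likewise for $s'$. So the symmetric part of $s-s'$ has norm at most $4\delta|s-s'|$, and hence $|\pi(s-s')|\ge(1-4\delta)|s-s'|$. Since the ball projects onto a ball of radius $r$, the intersection has Hausdorff measure at most $\omega(r/(1-4\delta))^d$.

Conversely, let $t$ be block-diagonal and skew-symmetric with $|t|\le(1-\delta)\delta$. Then $g=t+\sqrt{I+t^2}$ lies in $G$, and it satisfies $\pi(g)=t$ and $|g-I|\le|t|+|t|^2\le\delta$. Thus $\{g\in G:|g-I|\le\delta\}$ has Hausdorff measure at least $\omega((1-\delta)\delta)^d$. Dividing the two estimates proves the lemma.
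\end{proof}

\subsection{Rounding}

Given a mesh $s\in(0,1)$ and a shift $\sigma_s\in[0,1)$, let $Q_s(g)$ be the list of integers $\lfloor a/s+\sigma_s\rfloor$, where $a$ runs over the block entries of $g\in G$. Call $g$ \emph{$s$-safe} if every $a/s+\sigma_s$ is at distance greater than $\kappa$ from $\Z$. By averaging, we can fix $\sigma_s$ so that the unsafe elements have measure at most $2\kappa DL=O(m^{-2})$.

Choose a representative in each nonempty level set of $Q_s$, and let $[g]_s\in G$ be the representative of $g$. We will use two properties, the first of which follows from $\sqrt{DL}\le m$:
\begin{align}
Q_s(g)=Q_s(g')\quad&\Longrightarrow\quad|g-g'|\le ms,\label{eq:round1}\\
g\text{ is $s$-safe and }|g-g'|\le\kappa s\quad&\Longrightarrow\quad Q_s(g)=Q_s(g').\label{eq:round2}
\end{align}

\subsection{Piecewise rotations of a torus}

Let $\T=\R^D/\Z^D$. For $u\in\T$, let $\tilde u$ be its representative in $[0,1)^D$. For torus points, $\Delta u$ will always mean the real vector $\tilde u'-\tilde u$. Call $u$ \emph{interior} if $\tilde u\in[\kappa,1-\kappa]^D$. If $u$ is interior and $u'=u+h$ for some $h\in\R^D$ with $|h|<\kappa$, then $\Delta u=h$.

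\begin{lemma}\label{lem:rotate}
For each $A\in G$ there are a measure-preserving bijection $\Phi_A$ of $\T$ and a set of points of measure $1-O(m^{-2})$, called \emph{regular} for $\Phi_A$, such that
\[
\Phi_A(u+h)=\Phi_A(u)+Ah\qquad\text{whenever $u$ is regular and $|h|\le\kappa$.}
\]
We may take $\Phi_I$ to be the identity, with every point regular.
\end{lemma}

\begin{proof}
Every element of $\SO(L)$ is a product of at most $\binom L2$ rotations in coordinate planes. Each of these is a product of two rotations through an angle $\phi$ with $|\phi|\le\pi/2$. We use the standard decomposition into three shears (see \cite{Pa}):
\[
\begin{pmatrix}\cos\phi&-\sin\phi\\ \sin\phi&\cos\phi\end{pmatrix}
=\begin{pmatrix}1&-\tan\frac\phi2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \sin\phi&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\phi2\\0&1\end{pmatrix}.
\]
Thus $A$ is a product of at most $3DL$ shears, each of operator norm at most $2$. Every partial product is an orthogonal matrix followed by at most two shears, so it has operator norm at most $4$.

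Suppose the shear $S$ adds $\alpha$ times coordinate $j$ to coordinate $i$. Associate with it the map of $\T$ that replaces $u_i$ by $u_i+\alpha\tilde u_j$. This is a measure-preserving bijection. If $\tilde u_j\in[5\kappa,1-5\kappa]$ and $|h|\le4\kappa$, then the images of $u+h$ and $u$ differ by $Sh$.

Let $\Phi_A$ be the composition of these maps. Call $u$ regular if the condition on $\tilde u_j$ holds at every stage. Since each stage preserves measure, the remaining points have measure at most $30\kappa DL=O(m^{-2})$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $u,w\in\T$ be interior, with $u$ regular for $\Phi_A$. Suppose that
\[
w'-w=\pm\bigl(\Phi_A(u')-\Phi_A(u)\bigr)+\zeta\quad\text{in }\T,
\]
where $\zeta\in\R^D$ and $|\zeta|\le\kappa^2$. If $|\Delta u|\le\kappa^2$ or $|\Delta w|\le\kappa^2$, then $\Delta w=\pm A\Delta u+\zeta$ in $\R^D$.
\end{lemma}

\begin{proof}
If $|\Delta u|\le\kappa^2$, regularity gives $w'=w\pm A\Delta u+\zeta$, and the claim follows because $w$ is interior. If $|\Delta w|\le\kappa^2$, put $h=\pm A^{\top}(\Delta w-\zeta)$. Then $|h|<\kappa$ and $\Phi_A(u+h)=\Phi_A(u')$. Since $\Phi_A$ is injective and $u$ is interior, $\Delta u=h$.
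\end{proof}

\section{Construction of the model}

We use the scales
\[
\eta=\kappa^3,\qquad\theta=\kappa^8,\qquad\eps=\theta^{L+1},\qquad 0<\delta\le\theta^{L+2}.
\]
The value of $\delta$ will be chosen to give the required $p$. For $g\in G$, define
\[
q_l(g)=\lfloor gv_l/\eta+\sigma_\eta\rfloor\in\Z^D,\qquad
\psi(g)=\sum_{l=1}^L\theta^lq_l(g)\in\R^D,\qquad
\Psi_g=\Phi_{[g]_\eps^{\top}},
\]
where the shift and the floor are applied coordinatewise. The vectors $q_1(g),\dots,q_L(g)$ together make up $Q_\eta(g)$, and $\psi(g)$ stores them at $L$ different scales in a single vector. We have $|q_l(g)|\le2\sqrt m/\eta$ and $|\psi(g)|\le\kappa^4$. The maps $\Psi_g$ range over a finite set, so all the sets below are measurable.

\paragraph{Vertices and cells.}
Let $\Omega=G\times\T^3$, and write $x=(x_0,x_1,x_2,x_3)$. Divide $\T^3$ into half-open cubes of side $\kappa^3$. Taking products with $G$ divides $\Omega$ into $m^{27D}$ sets of equal measure. By \eqref{eq:dims}, this number is a power of two not exceeding $2^m$. Subdivide further to obtain exactly $2^m$ cells of equal measure. If $y,y'$ share a cell, then
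\begin{equation}\label{eq:cell}
|\Delta y_i|\le\sqrt D\,\kappa^3\le\kappa^2\qquad(i=1,2,3).
\end{equation}

\paragraph{The relation.}
Let $W_0$ consist of the triples $(x,y,z)\in\Omega^3$ such that
\begin{gather}
|x_0y_0z_0-I|\le\delta,\label{eq:R0}\\
z_1=x_1+\Psi_{x_0}(y_1)+\psi(y_0)+\xi_1,\label{eq:R1}\\
x_2=y_2+\Psi_{y_0}(z_2)+\psi(z_0)+\xi_2,\label{eq:R2}\\
y_3=z_3+\Psi_{z_0}(x_3)+\psi(x_0)+\xi_3\label{eq:R3}
\end{gather}
for some $\xi_1,\xi_2,\xi_3\in\R^D$ of norm at most $\delta$. These conditions are invariant under the simultaneous cyclic permutations $x\to y\to z\to x$ and $1\to2\to3\to1$.

Let $\tau(\delta)$ be the volume of a ball of radius $\delta$ in $\R^D$. Fix any two of $x,y,z$. Condition \eqref{eq:R0} confines the group coordinate of the third to a set of measure $\nu(\delta)$. Given that coordinate, each of the other conditions confines one torus coordinate to a set of measure $\tau(\delta)$, because every $\Psi_g$ preserves measure. So the set of completions has measure exactly
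\[
p=\nu(\delta)\,\tau(\delta)^3.
\]
Thus every subset of $W_0$ satisfies (W1). Also, in a uniformly random triple of $W_0$, any two of the points are independent and uniform in $\Omega$.

\paragraph{The range of $p$.}
The level sets of the nonconstant analytic function $|g-I|^2$ on the connected group $G$ are null. Hence $p$ is continuous in $\delta$, and it tends to $0$ with $\delta$. The map $Q_{\delta/m}$ has at most $(3m/\delta)^{DL}$ level sets, each of diameter at most $\delta$, so $\nu(\delta)\ge(\delta/(3m))^{DL}$. Also $\tau(\delta)\ge(\delta/m)^D$. At $\delta=\theta^{L+2}$ we therefore have $p\ge\exp(-C_0m\log^2m)$ for an absolute constant $C_0\ge1$. It follows that every $p$ in Proposition~\ref{prop:model} is attained by an admissible $\delta$, which we now fix.

Comparing balls of radii $\delta$ and $10^{-3}$ by Lemma~\ref{lem:ball}, and using \eqref{eq:dims}, we also get
\begin{equation}\label{eq:pupper}
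p\le\nu(\delta)\le(1010\,\delta)^d\le\delta^{60m}.
\end{equation}

\paragraph{Good triples.}
Call a triple of $W_0$ \emph{good} if
\begin{itemize}
\item $x_0,y_0,z_0$ are $s$-safe for each $s\in\{\kappa,\eta,\eps\}$;
\item all nine torus coordinates are interior;
\item $y_1,z_2,x_3$ are regular for $\Psi_{x_0},\Psi_{y_0},\Psi_{z_0}$ respectively.
\end{itemize}
Each individual condition involves at most two of the three points, so it fails on an $O(m^{-2})$ fraction of $W_0$. The good triples therefore have measure at least $p/2$.

\paragraph{The tests.}
For $1\le l\le L$, apply to the pair $(y,z)$ the test
\[
T_l(y,z)=\ip{y_0v_l}{\tilde z_1}-\ip{z_0^{\top}v_l}{\tilde y_1},
\]
with width $\kappa^4\theta^l/4$ and modulus $\kappa^{-9}$. Put $P=P(y,z)=([y_0]_\kappa[z_0]_\kappa)^{-1}$, and apply four more tests,
\begin{align*}
S_0(y,z)&=\tr(Py_0z_0),& S_1(y,z)&=\ip{P^{\top}\tilde y_1}{\tilde z_1},\\
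S_2(y,z)&=\ip{\tilde y_2}{[y_0]_\eps^{\top}\tilde z_2},& S_3(y,z)&=\ip{\tilde y_3}{\tilde z_3},
\end{align*}
each with width $\delta^3$ and modulus $\lceil\delta^{-4}\rceil$. Define tests on $(z,x)$ and $(x,y)$ by the cyclic symmetry above.

Colour each good triple by the list of all its test colours. The number of colours is at most
\[
\bigl(\kappa^{-9L}\lceil\delta^{-4}\rceil^4\bigr)^3\le(\delta^{-2}\delta^{-17})^3=\delta^{-57}.
\]
Let $W$ be a colour class of largest measure. Its measure is at least $\delta^{60}p$, which is at least $p^{1/m}p$ by \eqref{eq:pupper}. This proves (W2).

\section{Verification of (W3)}

We treat $X$-linked edges; the same argument applies to the other two types by the cyclic symmetry. Fix $(x,y,z)\in W$. Let $(x,y',z')\in W$ be $X$-linked to it, and suppose that $y,y'$ share a cell or $z,z'$ share a cell.

The four pairs $(y,z)$, $(y',z')$, $(y,z')$, $(y',z)$ all lie in triples of $W$, so they have the same colour in every test. Since $|S_i|\le D$ everywhere, Lemma~\ref{lem:test} gives
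\begin{equation}\label{eq:S}
|\square S_i|<2\delta^3\qquad(i=0,1,2,3).
\end{equation}

\subsection*{Step 1: the group coordinates are close}

Put $A=[x_0]_\eps^{\top}$ and $\Delta\psi=\psi(y_0')-\psi(y_0)$. Subtract the two instances of \eqref{eq:R1}. By \eqref{eq:cell}, one of $|\Delta y_1|$ and $|\Delta z_1|$ is at most $\kappa^2$, so Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:lift1}
\Delta z_1=A\Delta y_1+\Delta\psi+\Delta\xi_1.
\end{equation}
Let $h_l=(\Delta y_0)v_l$, so that $|h_l|\le2\sqrt m$. Condition \eqref{eq:R0} says that $|z_0^{\top}-x_0y_0|\le\delta$. Hence
\begin{equation}\label{eq:dual}
|(\Delta z_0)^{\top}-x_0\Delta y_0|\le2\delta,
\end{equation}
and in particular $(\Delta z_0)^{\top}v_l$ is within $2\delta$ of $x_0h_l$. As in \eqref{eq:cancel}, the main terms involving $\Delta y_1$ cancel:
\begin{align}
\square T_l&=\ip{h_l}{\Delta z_1}-\ip{(\Delta z_0)^{\top}v_l}{\Delta y_1}\notag\\
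&=\ip{h_l}{\Delta\psi}+\ip{h_l}{(A-x_0^{\top})\Delta y_1}+O(\sqrt m\,\delta)\notag\\
&=\ip{h_l}{\Delta\psi}+O(m^2\eps).\label{eq:T}
\end{align}
Here we used $|\Delta y_1|\le\sqrt m$ and $|A-x_0^{\top}|\le m\eps$.

We claim that $Q_\eta(y_0)=Q_\eta(y_0')$. Suppose not, and let $l$ be least such that $\Delta q_l=q_l(y_0')-q_l(y_0)$ is nonzero. The floor function is monotone, so every coordinate contributes a nonnegative amount to $\ip{h_l}{\Delta q_l}$. Since $y_0$ is $\eta$-safe, a coordinate in which $\Delta q_l$ is nonzero contributes at least $\kappa\eta=\kappa^4$. Therefore
\[
\kappa^4\le\ip{h_l}{\Delta q_l}\le8m\kappa^{-3}.
\]
The terms of $\Delta\psi$ with index below $l$ vanish. Those with index above $l$ contribute $O(m\kappa^{-3}\theta^{l+1})=O(m^{-2}\kappa^4\theta^l)$ to \eqref{eq:T}. The error term in \eqref{eq:T} satisfies the same bound, because $\eps\le\theta^{l+1}$. Thus
\[
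\tfrac12\kappa^4\theta^l\le\square T_l\le\kappa^{-4}\theta^l.
\]
This contradicts Lemma~\ref{lem:test} with $w=\kappa^4\theta^l/4$ and $K=\kappa^{-9}$, and proves the claim.

By \eqref{eq:round1} and \eqref{eq:dual}, both $|\Delta y_0|$ and $|\Delta z_0|$ are now at most $m\eta+2\delta\le\kappa^2$. By \eqref{eq:round2} with $s=\kappa$, the matrix $P$ is the same for all four pairs. Moreover, \eqref{eq:round1} and \eqref{eq:R0} give
\begin{equation}\label{eq:P}
|P-x_0|=\bigl|[y_0]_\kappa[z_0]_\kappa-x_0^{\top}\bigr|\le2m\kappa+\delta\le3m^{-2}.
\end{equation}

\subsection*{Step 2: an exponential saving in the group coordinates}

Define
\[
a=y_0^{-1}y_0',\qquad b=z_0'z_0^{-1},\qquad g=z_0x_0y_0,\qquad g'=gab=z_0(x_0y_0'z_0')z_0^{-1}.
\]
The element $g$ is fixed, and both $g$ and $g'$ are within $\delta$ of $I$. The change of variables $(y_0',z_0')\mapsto(a^{-1},g')$ preserves Haar measure on $G^2$. Put
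\[
U=a^{-1}-I,\qquad V=b-I,\qquad E=g^{-1}g'-I=ab-I.
\]
Then
\begin{equation}\label{eq:UV}
V-U=a^{-1}E=E+UE,\qquad |V-U|=|E|=|g'-g|\le2\delta.
\end{equation}

Since $P$ is the same for all four pairs,
\[
\square S_0=\tr(P\,\Delta y_0\,\Delta z_0)=\tr\bigl(z_0Py_0\,U^{\top}V\bigr).
\]
By \eqref{eq:P} we have $|z_0Py_0-I|\le4m^{-2}$, so \eqref{eq:S} yields
\[
|\ip UV|\le2\delta^3+4m^{-2}|U||V|.
\]
Substituting this into $|U|^2+|V|^2=|V-U|^2+2\ip UV$ gives
\begin{equation}\label{eq:close}
|\Delta y_0|=|U|\le3\delta,\qquad|\Delta z_0|=|V|\le3\delta.
\end{equation}
It follows that $|\ip UV|\le40m^{-2}\delta^2$. The identity $|U+V|^2=|V-U|^2+4\ip UV$ now gives $|U+V|\le|g'-g|+13\delta/m$. By \eqref{eq:UV}, we have $U+V=2U+E+UE$ with $|UE|\le6\delta^2$. Hence
\begin{equation}\label{eq:half}
\bigl|a^{-1}-(I-\tfrac12E)\bigr|\le\tfrac12|g'-g|+0.01\delta.
\end{equation}
The centre of this ball depends only on $g'$ and the fixed element $g$. We bound the measure of the possible pairs $(a^{-1},g')$ in two cases.

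Suppose first that $|g'-g|\le1.8\delta$. Then \eqref{eq:half} confines $a^{-1}$ to a ball of radius $0.91\delta$. As $g'$ ranges over a set of measure at most $\nu(\delta)$, Lemma~\ref{lem:ball} shows that these pairs have measure at most $0.92^d\nu(\delta)^2$.

Suppose instead that $|g'-g|>1.8\delta$. The matrices $s=g-I$ and $s'=g'-I$ have norm at most $\delta$, so $\ip s{s'}<-0.62\delta^2$. Therefore
\[
|s'+0.62s|^2\le(1-0.62^2)\delta^2<(0.79\delta)^2.
\]
So $g'$ lies in a fixed ball of radius $0.79\delta$. For each $g'$, \eqref{eq:half} confines $a^{-1}$ to a ball of radius $1.01\delta$. By Lemma~\ref{lem:ball}, these pairs have measure at most $(0.8\cdot1.03)^d\nu(\delta)^2$.

Altogether, $(y_0',z_0')$ lies in a set that depends only on $(x,y,z)$ and has measure at most
\begin{equation}\label{eq:saving}
2\cdot0.92^d\,\nu(\delta)^2.
\end{equation}

\subsection*{Step 3: the torus coordinates}

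Since $3\delta\le\kappa\eps$, it follows from \eqref{eq:close} and \eqref{eq:round2} that $Q_\eps$ and $Q_\eta$ agree on $y_0,y_0'$ and on $z_0,z_0'$. The same is then true of $\psi$ and $\Psi$. Put $B=[y_0]_\eps^{\top}$. Subtract the two instances of each of \eqref{eq:R2} and \eqref{eq:R3}, and apply Lemma~\ref{lem:lift} and \eqref{eq:cell}, using $\Phi_B$ and $\Phi_I$ respectively. Together with \eqref{eq:lift1}, this gives
\[
\Delta z_1=A\Delta y_1+\Delta\xi_1,\qquad
\Delta y_2=-B\Delta z_2-\Delta\xi_2,\qquad
\Delta y_3=\Delta z_3+\Delta\xi_3.
\]
Consequently
\begin{align*}
\square S_1&=\ip{P^{\top}\Delta y_1}{A\Delta y_1+\Delta\xi_1},\\
\square S_2&=-\ip{\Delta y_2}{\Delta y_2+\Delta\xi_2},\\
\square S_3&=\ip{\Delta y_3}{\Delta y_3-\Delta\xi_3}.
\end{align*}
We have $|\Delta\xi_i|\le2\delta$, and $|P^{\top}-A|\le1/2$ by \eqref{eq:P}. So \eqref{eq:S} gives
\[
\tfrac12|\Delta y_i|^2-2\delta|\Delta y_i|<2\delta^3\qquad(i=1,2,3),
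\]
and hence $|\Delta y_i|\le5\delta$.

Thus $(y_1',y_2',y_3')$ lies in a fixed set of measure $5^{3D}\tau(\delta)^3$. Given $x$, $y'$ and $z_0'$, the relations \eqref{eq:R1}--\eqref{eq:R3} confine $(z_1',z_2',z_3')$ to a set of measure $\tau(\delta)^3$. By \eqref{eq:saving} and Fubini's theorem, the pairs $(y',z')$ in (W3) lie in a set of measure at most
\[
2\cdot0.92^d\cdot5^{3D}\,\nu(\delta)^2\tau(\delta)^6=2\cdot0.92^d\cdot5^{3D}p^2\le2^{-4m}p^2.
\]
The last inequality holds because $d\ge120m$, $0.92^{120}<2^{-14}$ and $D=o(m)$. This proves (W3), and completes the proofs of Proposition~\ref{prop:model} and Theorem~\ref{thm:main}. \qed

\end{document}
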